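\documentclass[10pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\X}{\mathcal{X}}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Alt}{Alt}

\begin{document}

\title[Invariant subalgebras and normal FC-subgroups]{On the characterization of groups whose invariant von Neumann subalgebras come from subgroups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the problem of deciding which discrete groups, amenable or not, have the invariant subalgebra rigidity (ISR) property. We solve it for every group without a nontrivial normal elementary abelian $2$-subgroup: such a group has the ISR property if and only if it has no nontrivial normal FC-subgroup. In particular, a torsion-free group has the ISR property exactly when it has no nontrivial abelian normal subgroup. Our criterion is equivalent to a hereditary form of the relative Kleppner condition, and the proof also covers twisted group von~Neumann algebras and subalgebras that are only invariant under a normal subgroup. As an application we show that the ISR property does not pass to normal subgroups, answering a question of Dudko and Jiang.
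\end{abstract}

\maketitle

\section{Introduction}

A discrete group $G$ acts by conjugation on its von~Neumann algebra $W^*(G)$, and each normal subgroup $N$ gives an invariant subalgebra $W^*(N)$. Following Amrutam and Jiang \cite{AJ}, one says that $G$ has the \emph{ISR property} if there are no other invariant von~Neumann subalgebras. Such subalgebras are the most accessible regular subalgebras of $W^*(G)$, and classifying them amounts to a noncommutative normal subgroup theorem.

After work on invariant subfactors in \cite{AB,CD}, the ISR property was established for higher rank lattices \cite{KP}, for torsion-free nonamenable hyperbolic groups \cite{AJ}, and for acylindrically hyperbolic groups with trivial amenable radical \cite{CDS}. Chifan, Das and Sun conjectured that a trivial amenable radical always suffices. A key tool in that direction is the theorem of \cite{AHO} that invariant amenable subalgebras lie in the von~Neumann algebra of the amenable radical.

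This tool gives no information when $G$ is amenable, and here the known results concern special classes. The finitary symmetric group \cite{JZ} and the full groups of simple Bratteli diagrams \cite{DJ} have the ISR property, by arguments using the classification of their characters. Further examples are given in \cite{ADJS}. The widest class treated so far appears to be that of finite products of mixed identity-free groups, due to Amrutam, Klisse and Pagliero \cite{AKP}. On the other hand, the ICC groups $\Z\wr\Z$ and $A_5\wr\Z$ fail the property \cite{AJ,DJ}. Dudko and Jiang point out in \cite[Section~3]{DJ} that it is unclear which conditions on an amenable ICC group yield the ISR property, and they ask whether the property is inherited by normal subgroups.

Recall that an \emph{FC-group} is a group whose conjugacy classes are all finite. The two wreath products above have nontrivial normal FC-subgroups. We show that this is the only obstruction, and that amenability plays no role. More precisely, for an arbitrary group $G$ we prove the implications
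\begin{align*}
&\text{$G$ has no nontrivial normal FC-subgroup}\\
&\quad\Longrightarrow\ \text{$G$ has the ISR property}\\
&\quad\Longrightarrow\ \text{every normal FC-subgroup of $G$ is an elementary abelian $2$-group.}
\end{align*}
The second one is elementary and essentially known. Together they characterize the ISR property among all groups with no nontrivial normal elementary abelian $2$-subgroup (Corollary~\ref{char}). For the remaining groups both behaviors occur, and we do not obtain a criterion (Remark~\ref{two}). As FC-groups are amenable, the conjecture from \cite{CDS} is a special case of the first implication. Most of the work, however, is needed for groups having many amenable, and even locally finite, normal subgroups.

The last step of our proof uses the \emph{relative Kleppner condition} of B\'edos and Omland \cite{BO}. They observed that an element intertwining the unitaries of a normal subgroup $H$ has Fourier coefficients of constant modulus along suitable $H$-conjugacy classes, so that it vanishes when these classes are infinite. We impose their condition on every subgroup normalized by $H$, and we also compare moduli of Fourier coefficients for a pair of elements $x,y$ such that $x$ commutes with all $H$-conjugates of $y$. Since only moduli are involved, a $2$-cocycle causes no extra difficulty. The comparison of coefficients under a unique product assumption was used in \cite{AJ} for free pairs of elements. We obtain unique products from Neumann's separation lemma instead, in the spirit of the $\Delta$-methods for group rings \cite{Pas}.

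Section~\ref{prelim} collects notation and the known results that we use. In Section~\ref{fourier} we show that the level sets of the Fourier coefficients of $x$ and $y$ permute with most conjugates of each other. Section~\ref{almost} is purely group-theoretic and turns this into commutation. The main result, Theorem~\ref{main}, is proved in Section~\ref{invariant}. It deals with $H$-invariant subalgebras, and therefore also with the relative ISR property studied in \cite{Am,AD,AKP}. Examples are discussed in Section~\ref{ex}.

\section{Preliminaries and known results}\label{prelim}

Throughout, $G$ is a discrete group with identity $e$, $H$ is a normal subgroup of $G$, and $\sigma\in Z^2(G,\T)$ is a normalized $2$-cocycle. We write $h\cdot g=hgh^{-1}$, and similarly $h\cdot S$ for a subset $S$. For a subgroup $K$, the \emph{$K$-class} of $g$ is $K\cdot g$, and $Z_K(g)$ is the centralizer of $g$ in $K$. An element $h$ \emph{normalizes} a subset $S$ if $h\cdot S=S$. The trivial group counts as ICC.

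\subsection{Twisted group von Neumann algebras}
The algebra $M=W^*(G,\sigma)$ is generated by the unitaries $\lambda(g)$ on $\ell^2(G)$ given by $\lambda(g)\delta_t=\sigma(g,t)\delta_{gt}$. We omit $\sigma$ when it is trivial. Let $\tau$ be the canonical trace and set $\gamma_h=\operatorname{Ad}\lambda(h)$. For $x\in M$, put $\widehat x=x\delta_e\in\ell^2(G)$, so $\widehat x(g)=\tau(\lambda(g)^*x)$, and let $\supp x$ be the support of $\widehat x$. We have
\begin{equation}\label{coef}
\widehat{xy}(g)=\sum_{st=g}\sigma(s,t)\,\widehat x(s)\,\widehat y(t),\qquad
|\widehat{\gamma_h(x)}(h\cdot g)|=|\widehat x(g)|=|\widehat{x^*}(g^{-1})|.
\end{equation}
For a subgroup $N$, the \emph{subgroup algebra} $W^*(N,\sigma)$ generated by $\lambda(N)$ consists of the elements supported in $N$.

By a subalgebra we always mean a von~Neumann subalgebra $P$ containing $1$. We let $G_P$ denote the subgroup generated by the supports of its elements. We call $P$ \emph{$H$-invariant} if $\gamma_h(P)=P$ for all $h\in H$. In that case $H$ normalizes $G_P$.

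\subsection{The relative Kleppner condition}
Let $K$ be a normal subgroup of a group $N$. For the trivial cocycle, the relative Kleppner condition for $(N,K,1)$ says that every element of $N\setminus K$ has an infinite $K$-class \cite[Definition~4.5]{BO}. We use the following form of \cite[Lemma~4.1 and Proposition~4.7]{BO}.

\begin{lemma}\label{klep}
Let $K\lhd N\leq G$. If $K$ is ICC and $(N,K,1)$ satisfies the relative Kleppner condition, then $W^*(K,\sigma)'\cap W^*(N,\sigma)=\C1$.
\end{lemma}

\begin{proof}
If $x$ belongs to this relative commutant, then $|\widehat x|$ is constant on $K$-classes by \eqref{coef}. Being square summable, it vanishes on $N\setminus\{e\}$.
\end{proof}

\begin{lemma}\label{hered}
The following conditions are equivalent:
\begin{itemize}
\item[(i)] No nontrivial FC-subgroup of $G$ is normalized by $H$.
\item[(ii)] $H$ has no nontrivial normal FC-subgroup, and its centralizer in $G$ is trivial.
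\item[(iii)] For every subgroup $N$ normalized by $H$, the group $N\cap H$ is ICC and $(N,N\cap H,1)$ satisfies the relative Kleppner condition.
\end{itemize}
\end{lemma}

\begin{proof}
An element centralizing $H$ generates a cyclic group normalized by $H$, so (i) implies (ii). Assume (ii), and let $Y$ be the group of elements of $N$ with finite $(N\cap H)$-class. Then $H$ normalizes $Y$, and $Y\cap H$ is an FC-group, hence trivial. As $[Y,H]\subset Y\cap H$, the group $Y$ centralizes $H$, so $Y=\{e\}$. This is (iii). Finally, (iii) applied to an FC-subgroup $N$ gives (i).
\end{proof}

\begin{definition}
When these conditions hold, we say that $(G,H)$ satisfies \emph{the hereditary Kleppner condition}.
\end{definition}

It follows from (iii) that every nontrivial subgroup normalized by $H$ then meets $H$ nontrivially, and that every $g\neq e$ has an infinite $H$-class. For $H=G$, the condition says that $G$ has no nontrivial normal FC-subgroup, or equivalently that every normal subgroup of $G$ is ICC.

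\subsection{A necessary condition}
The next result combines observations from \cite[Section~3]{AJ} and \cite[Section~3]{DJ}.

\begin{proposition}\label{nec}
Assume that every $H$-invariant subalgebra of $W^*(G)$ is a subgroup algebra. Then every FC-subgroup $L$ normalized by $H$ is an elementary abelian $2$-group.
\end{proposition}

\begin{proof}
The center of $W^*(L)$ is $H$-invariant and contains the sum over each conjugacy class of $L$. Being a subgroup algebra, it contains $\lambda(L)$, so $L$ is abelian. Inversion on $L$ then induces an automorphism of $W^*(L)$. Its fixed point algebra is $H$-invariant and contains $\lambda(g)+\lambda(g^{-1})$ for every $g\in L$. Hence it contains $\lambda(g)$, which means that $g=g^{-1}$.
\end{proof}

\subsection{Some facts from group theory}\label{facts}
We will use the following classical results.
\begin{itemize}
\item[(A)] (Neumann's separation lemma, \cite[Lemma~2.3]{Neu}.) Let a group $L$ act on a set with finite subsets $X$ and $Y$. If all points of $X$ have infinite orbits, then $lX\cap Y=\emptyset$ for some $l\in L$.
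\item[(B)] (Jordan--Wielandt, \cite[Theorem~3.3D]{DM}.) A primitive permutation group on an infinite set $\Omega$ that has a nontrivial element of finite support contains the finitary alternating group $\Alt(\Omega)$. Recall also that $\Alt(\Omega)$ is simple and has trivial centralizer in the symmetric group. In particular, it has no proper subgroup of finite index.
\item[(C)] (\cite[12.1.4]{Rob}.) An abelian subnormal subgroup of a group lies in its Hirsch--Plotkin radical, the largest locally nilpotent normal subgroup.
\item[(D)] (Wielandt, \cite[13.3.1]{Rob}.) Two distinct nonabelian simple subnormal subgroups of a group commute.
\end{itemize}

Let $I$ be the set of finite subsets of $G$. Fix an ultrafilter $\U$ on $I$ containing $\{i: i\supset i_0\}$ for each $i_0\in I$. ``For most $i$'' refers to $\U$. We regard $G$ as a subgroup of its ultrapower $G^\U$. When a family $(h_i)_{i\in I}$ in $H$ has been chosen, $\tilde r\in G^\U$ denotes the class of $(h_i\cdot r)_i$, and $\tilde R=\{\tilde r:r\in R\}$ for $R\subset G$.

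\section{Looking at Fourier coefficients}\label{fourier}

In this section no assumption is made on $(G,H)$. We fix $x,y\in M$ with $\|\widehat x\|_2=\|\widehat y\|_2=1$, and set $a=|\widehat x|$ and $b=|\widehat y|$.

\begin{lemma}\label{estimate}
Let $S,R\subset G$ be finite, and put
\[
\varepsilon=\|a1_{G\setminus S}\|_2+\|b1_{G\setminus R}\|_2,\qquad
F=(S^{-1}S\cup SS^{-1}\cup R^{-1}R\cup RR^{-1})\setminus\{e\}.
\]
Let $h\in H$ satisfy $F\cap h\cdot F=\emptyset$. Then the modulus of the coefficient of $x\gamma_h(y)$ at $g$ is within $\varepsilon$ of $a(s)b(r)$ if $g=s(h\cdot r)$ with $(s,r)\in S\times R$, and is at most $\varepsilon$ if $g\notin S(h\cdot R)$. The same holds for $\gamma_h(y)x$, with $(h\cdot r)s$ in place of $s(h\cdot r)$.
\end{lemma}

\begin{proof}
By \eqref{coef}, the coefficient is a sum over the pairs $(s,r)$ with $s(h\cdot r)=g$, and the term of $(s,r)$ has modulus $a(s)b(r)$. At most one such pair lies in $S\times R$, because $s(h\cdot r)=s'(h\cdot r')$ gives $s'^{-1}s=h\cdot(r'r^{-1})$. By the Cauchy--Schwarz inequality, the other terms contribute at most $\varepsilon$. The second product is treated in the same way.
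\end{proof}

\begin{proposition}\label{permute}
Assume that $x$ commutes with $\gamma_h(y)$ for every $h\in H$. Let $\alpha,\beta>0$, and consider the finite sets $S=\{a\geq\alpha\}$ and $R=\{b\geq\beta\}$. Then there is a finite set $F\subset G\setminus\{e\}$ such that
\[
S(h\cdot R)=(h\cdot R)S\quad\text{whenever $h\in H$ and $F\cap h\cdot F=\emptyset$.}
\]
\end{proposition}

\begin{proof}
Suppose not. For each $i\in I$, choose $h_i\in H$ such that $i\cap h_i\cdot i\subset\{e\}$ and $S(h_i\cdot R)\neq(h_i\cdot R)S$. Then $G\cap\tilde G=\{e\}$ in $G^\U$. Hence the maps $(s,r)\mapsto s\tilde r$ and $(s,r)\mapsto\tilde rs$ are injective on $G\times G$.

For $g=(g_i)\in G^\U$, let $c(g)$ be the limit along $\U$ of the modulus of the coefficient of $x\gamma_{h_i}(y)$ at $g_i$. Applying Lemma~\ref{estimate} to larger and larger finite sets, we see that $c(s\tilde r)=a(s)b(r)$, and that $c$ vanishes outside $G\tilde G$. Since $x\gamma_{h_i}(y)=\gamma_{h_i}(y)x$, we also get that $c(\tilde rs)=a(s)b(r)$, and that $c$ vanishes outside $\tilde GG$. With $A=\supp x$ and $B=\supp y$, there is therefore a bijection $(s,r)\mapsto(s',r')$ of $A\times B$ such that
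\begin{equation}\label{match}
s\tilde r=\tilde r's'\quad\text{and}\quad a(s)b(r)=a(s')b(r').
\end{equation}
Write $r'=s*r$. For fixed $s$, the map $r\mapsto s*r$ is injective. Indeed, $s*r_1=s*r_2$ gives $\tilde r_2^{-1}\tilde r_1\in G\cap\tilde G$.

We claim that $b(s*r)=b(r)$. Let $t>0$, and put $D=\{b\geq t\}$ and $D_s=\{r\in B:s*r\in D\}$. By \eqref{match},
\[
\sum_{s\in A}a(s)^2\sum_{r\in D_s}b(r)^2=\sum_{(s',r')\in A\times D}a(s')^2b(r')^2=\sum_{r\in D}b(r)^2.
\]
Now $|D_s|\leq|D|$, and $D$ is the unique subset of $B$ with at most $|D|$ elements on which the sum of $b^2$ is maximal. As $\sum_s a(s)^2=1$, we must have $D_s=D$ for every $s\in A$. Since $t$ was arbitrary, the claim follows.

By \eqref{match} we then also have $a(s')=a(s)$. So the bijection preserves $S\times R$, that is, $S\tilde R=\tilde RS$. This contradicts the choice of the $h_i$.
\end{proof}

\section{On almost commuting elements}\label{almost}

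\emph{In this section we assume that $(G,H)$ satisfies the hereditary Kleppner condition.}

\begin{definition}
Two elements $s,r\in G$ \emph{almost commute} if there is a finite set $F\subset G\setminus\{e\}$ such that $s$ commutes with $h\cdot r$ whenever $h\in H$ and $F\cap h\cdot F=\emptyset$.
\end{definition}

This relation is symmetric, and the elements that almost commute with a given one form a subgroup. We will first show that sets as in Proposition~\ref{permute} consist of almost commuting elements. We then show that almost commuting elements of $H$ commute.

\begin{lemma}\label{normalize}
Let $S,R\subset G$ be finite and nonempty. Let $E,F\subset G\setminus\{e\}$ be finite, with $(R^{-1}R\cup RR^{-1})\setminus\{e\}\subset F$. Assume that
\[
S(h\cdot R)=(h\cdot R)S\quad\text{whenever $h\in H$ and $E\cap h\cdot F=\emptyset$.}
\]
Then there is a finite set $E'\subset G\setminus\{e\}$ such that every $s\in S$ normalizes $h\cdot R$ whenever $h\in H$ and $E'\cap h\cdot F=\emptyset$.
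\end{lemma}

\begin{proof}
Suppose not. For each $i\in I$, choose $h_i\in H$ such that $i\cap h_i\cdot F=\emptyset$ and some element of $S$ does not normalize $h_i\cdot R$. Let $N$ be the subgroup generated by $H\cdot S$, and put $L=N\cap H$. By a \emph{box} we mean a product of finitely many sets of the form $k\cdot S$ or $k\cdot S^{-1}$ with $k\in H$. The boxes are finite, they cover $N$, and they are permuted by $H$.

\smallskip
\emph{Step 1: boxes permute with $\tilde R$.}
For $k\in H$, the sets $k\cdot E$ and $h_i\cdot F$ are disjoint for most $i$. Hence $(k\cdot S)\tilde R=\tilde R(k\cdot S)$. Since $\tilde F\cap G=\emptyset$, the cosets $tN$ with $t\in\tilde R$ are distinct, and so are the cosets $Nt$.

Each $s\in k\cdot S$ maps the finite set $\{tN:t\in\tilde R\}$ into itself by left multiplication, hence permutes it. Given $t'\in\tilde R$, we can therefore find $t\in\tilde R$ and $s'\in k\cdot S$ with $st=t's'$, that is, $s^{-1}t'=ts'^{-1}$. Together with the same argument on the right, this shows that $k\cdot S^{-1}$ also permutes with $\tilde R$. Thus
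\begin{equation}\label{box}
B\tilde R=\tilde RB\quad\text{for every box $B$.}
\end{equation}

\emph{Step 2: a map preserving all boxes.}
The group $N$ acts on the left on $\{tN:t\in\tilde R\}$ and on the right on $\{Nt:t\in\tilde R\}$. Let $N_0$ be the intersection of the two kernels, a normal subgroup of finite index in $N$. Fix $t\in\tilde R$, and define $\theta\colon N_0\to N$ by $\theta(v)=t^{-1}vt$. From \eqref{box} and the distinctness of the cosets we get, for $v\in N_0$ and every box $B$,
\begin{equation}\label{theta}
v\in B\iff\theta(v)\in B.
\end{equation}
The group $N\cap t^{-1}Nt$ contains $N_0$, and it contains $\theta(N_0)$ as a subgroup of finite index. So $\theta(N_0)$ contains a normal subgroup $N'$ of finite index in $N$. Set
\[
K_0=\{k\in L: k\text{ normalizes }N'\cap B\text{ for every box }B\}.
\]
This is a normal subgroup of $L$.

Let $w\in N_0\cap H$ and put $d=w^{-1}\theta(w)$. As $H$ is normal in $G$, we have $d\in L$. If $u\in N'\cap B$, then $u=\theta(v)$ with $v\in N_0\cap B$. Using \eqref{theta} for the box $w\cdot B$, we get
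\[
dud^{-1}=w^{-1}\,\theta(wvw^{-1})\,w\in B.
\]
Hence $d\in K_0$.

\smallskip
\emph{Step 3: $K_0$ is trivial.}
Let $K\leq L$ be generated by $H\cdot K_0$, and put $N_1=\bigcap_{h\in H}h\cdot N'$. Each $h\cdot K_0$ normalizes $N_1\cap B$ for every box $B$. So all elements of $N_1$ have finite $K$-classes. Then $K\cap N_1$ is an FC-group normalized by $H$, hence trivial. Consequently $K$ embeds in a Cartesian power of the finite group $N/N'$. In particular, $K$ is locally finite, and its locally nilpotent subgroups are nilpotent.

Assume that $K_0\neq\{e\}$. Either $K_0\cap N'$ is trivial and $K_0$ is finite, or $K_0\cap N'$ contains a nontrivial element, which has a finite $K_0$-class. In both cases $K_0$ has a nontrivial finite normal subgroup. So it has a finite simple subnormal subgroup $W$, and $W$ is subnormal in $K$ and in $H$.

If $W$ is abelian, then by (C) the Hirsch--Plotkin radical of $K$ is nontrivial. It is nilpotent, so its center is a nontrivial abelian normal subgroup of $H$. If $W$ is nonabelian, then by (D) its distinct $H$-conjugates commute, so they generate a normal FC-subgroup of $H$. Both cases are excluded by our assumption.

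\smallskip
\emph{Step 4: conclusion.}
By Steps 2 and 3, every $t\in\tilde R$ centralizes $L_0=N_0\cap H$. This group is normal in $N$ and has finite index in $L$. Let $s\in S$ and $t\in\tilde R$, and write $st=t's'$ with $t'\in\tilde R$ and $s'\in S$. Then $s$ and $s'$ act in the same way on $L_0$, so $s^{-1}s'\in N$ has a finite $L$-class. Lemma~\ref{hered}(iii) gives $s=s'$. Thus every $s\in S$ normalizes $\tilde R$, contradicting the choice of the $h_i$.
\end{proof}

\begin{corollary}\label{supports}
If $x,y\in M$ and $x$ commutes with $\gamma_h(y)$ for all $h\in H$, then every $s\in\supp x$ almost commutes with every $r\in\supp y$.
\end{corollary}

\begin{proof}
After scaling $x$ and $y$, Proposition~\ref{permute} gives finite sets $S\ni s$, $R\ni r$ and $F$. Enlarging $F$, we may apply Lemma~\ref{normalize} with $E=F$. We find $E'$ such that $s$ normalizes $h\cdot R$ whenever $E'\cap h\cdot F=\emptyset$. Equivalently, $R$ permutes with $k\cdot\{s\}$ whenever $k\in H$ and $F\cap k\cdot E'=\emptyset$. Now apply Lemma~\ref{normalize} to $(R,\{s\},F,E')$ in place of $(S,R,E,F)$. We get a finite set $E''$ such that $r$ commutes with $k\cdot s$ whenever $E''\cap k\cdot E'=\emptyset$.
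\end{proof}

The next lemma rules out certain finitary actions.

\begin{lemma}\label{finitary}
Let $R\subset G\setminus\{e\}$ be finite and nonempty, and let $H$ act on $\X=\{h\cdot R:h\in H\}$. Put
\[
\Sigma=\{(h\cdot f)f^{-1}:h\in H,\ f\in H\cdot R\}\subset H.
\]
There is no integer $m$ such that every element of $\Sigma$ moves at most $m$ points of $\X$.
\end{lemma}

\begin{proof}
Assume that $m$ exists. Let $T$ be generated by $H\cdot R$, let $N$ be generated by $\Sigma$, and let $W$ be generated by the elements $(n\cdot f)f^{-1}$ with $n\in N$ and $f\in H\cdot R$. All three groups are normalized by $H$, and $W\leq N\leq T\cap H$.

It suffices to show that $W$ has finite orbits on $\X$. Indeed, all elements of $T$ then have finite $W$-classes, so $W$ is an FC-group, hence trivial. Then $N$ centralizes $T$, so $N$ is abelian, hence trivial. This means that $R$ centralizes $H$, which is impossible.

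As $H$ is transitive on $\X$ and normalizes $N$, we may assume that all $N$-orbits in $\X$ are infinite. A proper block of imprimitivity in such an orbit is moved off itself by some element of $\Sigma$, so it has at most $m$ points. In each orbit we may therefore choose a system of maximal proper blocks. It is infinite, and $N$ acts on it primitively by permutations of finite support. By (B), the image of $N$ contains the alternating group. We will show that $W$ preserves all the chosen blocks.

Let $p\in\X$ and $f\in p$. Let $\Omega$ be the block system in the $N$-orbit of $p$, and let $\omega\in\Omega$ be the block containing $p$. For $n,n'\in N$, put
\[
d(n,n')=(n\cdot f)(n'\cdot f)^{-1}\in N.
\]
This element commutes with $Z_N(n\cdot f)\cap Z_N(n'\cdot f)$, which has finite index in the stabilizer of the two blocks $n\omega$ and $n'\omega$. So its image commutes with $\Alt(\Omega\setminus\{n\omega,n'\omega\})$. Hence $d(n,n')$ fixes every block other than $n\omega$ and $n'\omega$.

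Suppose that $d(n,e)$ acts nontrivially on $\Omega$. Then it is the transposition of $\omega$ and $n\omega$. Choose $n'$ with $n'\omega\notin\{\omega,n\omega\}$. The element $d(n,n')=d(n,e)d(n',e)^{-1}$ then sends $\omega$ to $n\omega$ or to $n'\omega$, although it must fix $\omega$. So $d(n,e)$ lies in the kernel $N_\Omega$ of the action of $N$ on $\Omega$.

Finally, let $\Omega'$ be the block system of any $N$-orbit. If $N_\Omega$ acts trivially on $\Omega'$, then so does $d(n,e)$. Otherwise the image of the normal subgroup $N_\Omega$ contains $\Alt(\Omega')$. Since $N_\Omega$ preserves the finite blocks $\omega$ and $n\omega$, it has a subgroup of finite index centralizing $f$ and $n\cdot f$. The image of this subgroup still contains $\Alt(\Omega')$, and it commutes with the image of $d(n,e)$. So $d(n,e)$ acts trivially on $\Omega'$ in this case too.
\end{proof}

\begin{proposition}\label{commute}
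If $s,r\in H$ almost commute, then they commute.
\end{proposition}

\begin{proof}
Let $F$ be as in the definition of almost commuting elements.

\smallskip
\emph{Step 1: invariant exceptional sets.}
Let $F_s$ be the union of the finite $Z_H(s)$-classes that meet $F$, and define $F_r$ likewise. We claim that, for $h\in H$,
\begin{equation}\label{tags}
F_s\cap h\cdot F_r=\emptyset\quad\Longrightarrow\quad s\text{ commutes with }h\cdot r.
\end{equation}
Assume the left side. By (A) there is $z'\in Z_H(r)$ such that $hz'\cdot(F\setminus F_r)$ misses $F_s$. Then $hz'\cdot F$ misses $F_s$. By (A) again, there is $z\in Z_H(s)$ such that $z\cdot(F\setminus F_s)$ misses $hz'\cdot F$. Then $z\cdot F\cap hz'\cdot F=\emptyset$, so $s$ commutes with $z^{-1}hz'\cdot r=z^{-1}h\cdot r$. Conjugating by $z$ gives \eqref{tags}.

We now replace $F_r$ by $F_r\cap H\cdot F_s$. This set is still $Z_H(r)$-invariant, and \eqref{tags} still holds. If it is empty, then \eqref{tags} with $h=e$ finishes the proof. So assume that $F_r\neq\emptyset$. We will derive a contradiction.

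\smallskip
\emph{Step 2: the elements of $F_r$ almost commute with $r$.}
Let $Y$ be the set of $g\in G$ for which there is a finite set $E_g$ such that $g$ commutes with $h\cdot r$ whenever $h\in H$ and $E_g\cap h\cdot F_r=\emptyset$. We may use $E_{g_1}\cup E_{g_2}$ for $g_1g_2^{-1}$, and $k\cdot E_g$ for $k\cdot g$ when $k\in H$. So $Y$ is a subgroup normalized by $H$.

If $F_s\cap h\cdot F_r=\emptyset$, then $h\cdot r\in Z_H(s)$ by \eqref{tags}, so $h\cdot r$ normalizes $F_s$. Lemma~\ref{normalize}, applied to $(F_s,\{r\},F_s,F_r)$, gives $F_s\subset Y$. Hence $F_r\subset Y$.

\smallskip
\emph{Step 3: a finitary action.}
Write $f'\preceq f$ if $f'$ has a finite $Z_H(f)$-class. This is a preorder. Choose $f_0$ minimal in $F_r$, and put
\[
R=\{f\in F_r:f\preceq f_0\},\qquad C=\bigcap_{f\in R}Z_H(f).
\]
By minimality, $C$ has finite index in $Z_H(f)$ for each $f\in R$. Moreover, all elements of $F_r\setminus R$ have infinite $C$-classes.

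Let $g\in Y\cap H$ and $h\in H$ satisfy $E_g\cap h\cdot R=\emptyset$. We claim that $g$ normalizes $h\cdot R$. By (A), choose $z\in C$ such that $hz\cdot(F_r\setminus R)$ misses $E_g\cup gh\cdot R$. Then $E_g$ misses
\[
hz\cdot F_r=h\cdot R\ \cup\ hz\cdot(F_r\setminus R).
\]
So $g\in Z_H(hz\cdot r)$, and therefore $g$ normalizes $hz\cdot F_r$. As $gh\cdot R$ misses the second part of this union, it lies in $h\cdot R$. This proves the claim.

Each element of $G$ belongs to at most $l=\sum_{f\in R}[Z_H(f):C]$ members of $\X=\{h\cdot R:h\in H\}$. Thus $g\in Y\cap H$ moves at most $l|E_g|$ points of $\X$. Since $R\subset Y$, the set $\Sigma$ of Lemma~\ref{finitary} lies in $Y\cap H$, and for $g\in\Sigma$ we can take $|E_g|\leq2\max_{f\in R}|E_f|$. This contradicts Lemma~\ref{finitary}.
\end{proof}

\section{Invariant subalgebras}\label{invariant}

\begin{proposition}\label{disjoint}
Assume that $(G,H)$ satisfies the hereditary Kleppner condition. If $P$ and $Q$ are commuting $H$-invariant subalgebras of $W^*(G,\sigma)$, then $G_P\cap G_Q=\{e\}$.
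\end{proposition}

\begin{proof}
By Corollary~\ref{supports}, the generators of $G_P$ almost commute with those of $G_Q$. Hence every element of $G_P$ almost commutes with every element of $G_Q$. By Proposition~\ref{commute}, the normal subgroup $G_P\cap G_Q\cap H$ of $H$ is abelian, hence trivial. As $H$ normalizes $G_P\cap G_Q$, this group is trivial too.
\end{proof}

\begin{theorem}\label{main}
Let $H$ be a normal subgroup of $G$, and assume that no nontrivial FC-subgroup of $G$ is normalized by $H$. Let $\sigma\in Z^2(G,\T)$. Then the $H$-invariant von~Neumann subalgebras of $W^*(G,\sigma)$ are precisely the algebras $W^*(N,\sigma)$, where $N$ is a subgroup normalized by $H$. All of them are factors.
\end{theorem}

\begin{proof}
These algebras are clearly $H$-invariant. They are factors by Lemmas~\ref{klep} and~\ref{hered}. Conversely, let $P$ be $H$-invariant, put $N=G_P$, and let $\mathcal E\colon M\to P$ be the trace-preserving conditional expectation. For $g\in G$, set
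\[
w_g=\lambda(g)^*\mathcal E(\lambda(g)).
\]
As in \cite{CD,CDS}, we use that
\begin{equation}\label{intertwine}
w_g\text{ commutes with every $z\in P$ such that }\gamma_g(z)\in P.
\end{equation}
This holds because $\mathcal E(\lambda(g))z=\mathcal E(\gamma_g(z)\lambda(g))=\gamma_g(z)\mathcal E(\lambda(g))$. Note also that $\mathcal E(\lambda(g))\neq0$ if and only if $g$ lies in the support of some element of $P$. In that case $g\in N$ and $w_g\in W^*(N,\sigma)$. If moreover $w_g$ is a scalar, then $\lambda(g)\in P$.

Let $h\in H$ lie in the support of an element of $P$. By \eqref{intertwine}, $w_h$ belongs to the $H$-invariant algebra $Q=P'\cap M$. So $\supp w_h\subset G_P\cap G_Q$, and $w_h$ is a scalar by Proposition~\ref{disjoint}. Setting $K=\{h\in H:\lambda(h)\in P\}$, which is a normal subgroup of $H$ contained in $N$, we have shown that
\begin{equation}\label{inK}
H\cap\supp z\subset K\quad\text{for all }z\in P.
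\end{equation}

Next, let $x\in P$ and $s\in\supp x$. By Lemma~\ref{estimate}, there is a finite set $F\subset G\setminus\{e\}$ such that $s(h\cdot s^{-1})$ lies in the support of $x\gamma_h(x^*)\in P$ whenever $F\cap h\cdot F=\emptyset$. This group element belongs to $H$, hence to $K$ by \eqref{inK}. So every such $h$ fixes the coset $Ks$ under conjugation.

Given $h_0\in H$, fact (A) provides $h\in H$ such that both $h\cdot F$ and $hh_0\cdot F$ miss $F$. Then $h$ and $hh_0$ fix $Ks$, and so does $h_0$. Therefore $shs^{-1}h^{-1}\in K$ for all $h\in H$. Taking $h\in K$, and applying the same to $x^*$, we see that $s$ normalizes $K$. Thus $K$ is normal in $N$, and $[H,N]\subset K$.

Let $Y$ be the group of elements of $N$ with finite $K$-class. It is normalized by $H$, and $[H,Y]\subset Y\cap K$. The latter is an FC-group normalized by $H$, hence trivial. So $Y$ centralizes $H$, and $Y=\{e\}$. In other words, $K$ is ICC and $(N,K,1)$ satisfies the relative Kleppner condition.

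For $s$ as above, $w_s\in W^*(N,\sigma)$ commutes with $W^*(K,\sigma)$ by \eqref{intertwine}. Lemma~\ref{klep} shows that $w_s$ is a scalar, so $\lambda(s)\in P$. These elements $s$ generate $N$, and we conclude that $P=W^*(N,\sigma)$.
\end{proof}

\begin{corollary}\label{char}
For any group $G$, the following conditions are equivalent:
\begin{itemize}
\item[(i)] $G$ has no nontrivial normal FC-subgroup.
\item[(ii)] Every $G$-invariant subalgebra of $W^*(G)$ is a factor.
\item[(iii)] $\C1$ is the only abelian $G$-invariant subalgebra of $W^*(G)$.
\item[(iv)] $G$ has the ISR property and has no nontrivial normal elementary abelian $2$-subgroup.
\end{itemize}
\end{corollary}

\begin{proof}
Theorem~\ref{main} with $H=G$ shows that (i) implies (ii) and (iv). Clearly (ii) implies (iii). If $L$ is a nontrivial normal FC-subgroup, then the center of $W^*(L)$ is nontrivial and invariant, so (iii) implies (i). Finally, (iv) implies (i) by Proposition~\ref{nec}.
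\end{proof}

Torsion-free FC-groups are abelian \cite[Section~14.5]{Rob}, so we get:

\begin{corollary}
A torsion-free group has the ISR property if and only if it has no nontrivial abelian normal subgroup.
\end{corollary}

Amrutam \cite{Am} says that $G$ has the \emph{relative ISR property} if, for every nontrivial normal subgroup $H$, all $H$-invariant subalgebras of $W^*(G)$ are subgroup algebras. Theorem~\ref{main} and Proposition~\ref{nec} give:

\begin{corollary}\label{relative}
If no nontrivial FC-subgroup of $G$ is normalized by a nontrivial normal subgroup, then $G$ has the relative ISR property. The converse holds when $G$ has no element of order two.
\end{corollary}

\begin{remark}\label{two}
Our results leave the ISR property undecided exactly when $G$ has nontrivial normal FC-subgroups and all of them are elementary abelian $2$-groups. Both answers occur in this case. The group $\Z_2\times\F_2$, where $\F_2$ is the free group of rank two, fails the property \cite[Example~3.4]{AJ}. An amenable group with the ISR property and a nontrivial abelian normal subgroup is constructed in \cite{ADJS}.
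\end{remark}

\section{Examples}\label{ex}

\subsection{Simple and just infinite groups}
An infinite simple group $G$ is ICC. Hence, for every $\sigma$, the only invariant subalgebras of $W^*(G,\sigma)$ are $\C1$ and $W^*(G,\sigma)$. This covers all infinite simple amenable groups, including the locally finite ones, without any knowledge of their characters.

More generally, suppose that $G$ has an infinite simple normal subgroup $G_0$ with trivial centralizer. Every nontrivial normal subgroup contains $G_0$, so $G$ has the relative ISR property by Lemma~\ref{hered} and Corollary~\ref{relative}. This recovers the results of \cite{JZ} on the finitary symmetric group and of \cite{AD} on Thompson's group $F$.

If $G$ is just infinite, a nontrivial normal FC-subgroup has finite index, so its elements have finite $G$-classes. It is torsion-free by Dietzmann's lemma, hence abelian. Thus a just infinite group has the ISR property if and only if it is not virtually abelian. This applies, for instance, to the first Grigorchuk group.

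\subsection{Passing to normal subgroups}
We now answer the question of Dudko and Jiang, using a version of McLain's group \cite[Section~12.1]{Rob}.

\begin{proposition}
There is a finitely generated amenable group with the ISR property that has a normal subgroup without the ISR property.
\end{proposition}

\begin{proof}
Let $U$ be the group of $\Z\times\Z$ matrices $1+X$ over the field with three elements, where $X$ is strictly upper triangular with finitely many nonzero entries. Denote the matrix units by $e_{ij}$. Let $G=U\rtimes\Z$, where $\Z$ shifts the indices. Then $G$ is amenable, and it is generated by $1+e_{01}$ and the shift.

The matrices $1+X$ with $X_{ij}=0$ unless $i\leq0<j$ form an abelian normal subgroup of $U$ of exponent $3$. So $U$ fails the ISR property by Proposition~\ref{nec}.

Let $L$ be a nontrivial normal subgroup of $G$. No element of $G\setminus U$ centralizes $U$, so $L$ contains some $u\in U\setminus\{1\}$. Choose $n$ such that $u-1$ is supported in $[-n,n]^2$, and choose $p<q$ with $\mu=(u^{-1})_{pq}\neq0$. For $i<-n$ and $j>n$, the group $L$ contains
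\[
c=u(1+e_{ip})u^{-1}(1-e_{ip})=1+e_{ip}(u^{-1}-1),
\]
and therefore also
\[
c(1+e_{qj})c^{-1}(1-e_{qj})=1+\mu e_{ij}.
\]
After shifting, we get $1+e_{ij}\in L$ whenever $j-i\geq k:=2n+2$. The conjugates of $1+e_{0k}$ by $1+e_{kj}$, for $j\geq2k$, are the distinct elements $1+e_{0k}-e_{0j}$. So $L$ is not an FC-group, and $G$ has the ISR property by Corollary~\ref{char}.
\end{proof}

\subsection{Invariant subfactors}
In Theorem~\ref{main} with $H=G$, it is not enough to assume that $G$ is ICC, even if one only considers subfactors.

\begin{example}
Let $\F_2=\langle a,b\rangle$ and $B=\F_2\times\langle c\rangle$, with $c$ of infinite order. Consider the ICC group $G=B\wr\Z$. Choose a unitary $v\in W^*(\langle c\rangle)$ whose support has at least two points, and let $o\colon\F_2\to\Z$ be the exponent sum of $a$.

The unitaries $\lambda(g)v^{o(g)}$, for $g\in\F_2$, form a representation of $\F_2$ with trace $\delta_e$. So they generate a factor $P_0\simeq W^*(\F_2)$. It is $B$-invariant because $v$ is central. Hence $P=\bigotimes_\Z P_0$ is a $G$-invariant subfactor of $W^*(G)$.

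If $P=W^*(N)$, then $N\subset\bigoplus_\Z B$, and $N$ contains the support of $\lambda(a)v$ in one copy of $B$. So it contains a nontrivial power of $c$, which is central in $N$. This is impossible since $P$ is a factor.
\end{example}

\begin{thebibliography}{99}

\bibitem{AB} V.~Alekseev and R.~Brugger, \emph{A rigidity result for normalized subfactors}, J. Operator Theory 86 (2021).

\bibitem{Am} T.~Amrutam, \emph{On relative invariant subalgebra rigidity property}, arXiv:2604.04835.

\bibitem{AD} T.~Amrutam and A.~Dudko, \emph{Relative invariant subalgebra rigidity for Thompson's group $F$}, arXiv:2606.01268.

\bibitem{ADJS} T.~Amrutam, A.~Dudko, Y.~Jiang and A.~Skalski, \emph{Invariant subalgebras rigidity for von Neumann algebras of groups arising as certain semidirect products}, preprint, 2025.

\bibitem{AHO} T.~Amrutam, Y.~Hartman and H.~Oppelmayer, \emph{On the amenable subalgebras of group von Neumann algebras}, J. Funct. Anal. 288 (2025).

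\bibitem{AJ} T.~Amrutam and Y.~Jiang, \emph{On invariant von Neumann subalgebras rigidity property}, J. Funct. Anal. 284 (2023).

\bibitem{AKP} T.~Amrutam, M.~Klisse and M.~Pagliero, \emph{Inner C$^*$-selfless groups}, arXiv:2610.40198.

\bibitem{BO} E.~B\'edos and T.~Omland, \emph{On reduced twisted group C$^*$-algebras that are simple and/or have a unique trace}, J. Noncommut. Geom. 12 (2018).

\bibitem{CD} I.~Chifan and S.~Das, \emph{Rigidity results for von Neumann algebras arising from mixing extensions of profinite actions of groups on probability spaces}, Math. Ann. 378 (2020).

\bibitem{CDS} I.~Chifan, S.~Das and B.~Sun, \emph{Invariant subalgebras of von Neumann algebras arising from negatively curved groups}, J. Funct. Anal. 285 (2023).

\bibitem{DM} J.~D.~Dixon and B.~Mortimer, \emph{Permutation groups}, Springer, 1996.

\bibitem{DJ} A.~Dudko and Y.~Jiang, \emph{A character approach to the ISR property}, arXiv:2410.14517.

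\bibitem{JZ} Y.~Jiang and X.~Zhou, \emph{An example of an infinite amenable group with the ISR property}, Math. Z. 307 (2024).

\bibitem{KP} M.~Kalantar and N.~Panagopoulos, \emph{On invariant subalgebras of group and von Neumann algebras}, Ergodic Theory Dynam. Systems 43 (2023).

\bibitem{Neu} P.~M.~Neumann, \emph{The structure of finitary permutation groups}, Arch. Math. 27 (1976).

\bibitem{Pas} D.~S.~Passman, \emph{The algebraic structure of group rings}, Wiley, 1977.

\bibitem{Rob} D.~J.~S.~Robinson, \emph{A course in the theory of groups}, 2nd ed., Springer, 1996.

\end{thebibliography}

\end{document}
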